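# Fefferman–Stein inequalities for polynomial ergodic averages along primes: all exponents and several parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove $L^p(\ell^r)$ maximal inequalities, for all $1<p,r<\infty$, for polynomial ergodic averages and truncated Cotlar operators over integers and primes. For the averages, each variable may have its own length, and the polynomial map is arbitrary. We also prove oscillation inequalities and almost everywhere convergence for these multi-parameter averages. The main new tool is an Ionescu–Wainger theorem for functions with values in iterated $\ell^r$ spaces.

## 1. Results

Let $T_1,\dots,T_{d_0}$ be commuting invertible measure-preserving maps of a $\sigma$-finite space $X$, and write $T^v=\prod T_i^{v_i}$. Let $P:\mathbb Z^k\to\mathbb Z^{d_0}$ be a polynomial map with integer coefficients, degree at most $d$, and $P(0)=0$. Put $w(n)=\prod_{i\le k}w_i(n_i)$, where each $w_i$ is either $1$ or the prime weight $n\mapsto 1_{\mathbb P}(|n|)\log|n|$.

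Let $\Omega\subset B(0,1)\subset\mathbb R^k$ be an open convex neighbourhood of $0$, and let $\Omega_t=t\Omega$. Let $\mathcal K$ satisfy, for some $\sigma\in(0,1]$ and all $0<s<t$,
$$|\mathcal K(x)|\lesssim|x|^{-k},\qquad \int_{\Omega_t\setminus\Omega_s}\mathcal K=0,\qquad |\mathcal K(x+y)-\mathcal K(x)|\lesssim\frac{|y|^\sigma}{|x|^{k+\sigma}}\quad(2|y|\le|x|).$$
For $t>0$ and $N\in[1,\infty)^k$ define
$$\mathcal A_tf=\frac{\sum_{n\in\Omega_t}w(n)\,f\circ T^{P(n)}}{\sum_{n\in\Omega_t}w(n)},\qquad \mathcal H_tf=\sum_{n\in\Omega_t\setminus\{0\}}w(n)\mathcal K(n)\,f\circ T^{P(n)},$$
$$\mathbf A_Nf=\frac{\sum_{1\le n_i\le N_i}w(n)\,f\circ T^{P(n)}}{\sum_{1\le n_i\le N_i}w(n)}.$$
An average with zero denominator is taken to be $0$.

A *mixed space* is $E=\ell^{r_1}(\ell^{r_2}(\cdots\ell^{r_m}))$ with $1<r_i<\infty$; we allow $E=\mathbb C$. Operators, absolute values and suprema act coordinatewise on $E$-valued functions.

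**Theorem 1.** Let $1<p<\infty$, let $E$ be a mixed space, and let $\mathcal M_t$ be $\mathcal A_t$ or $\mathcal H_t$. Then
$$\Big\|\sup_{t>0}|\mathcal M_tf|\Big\|_{L^p(X;E)}\lesssim\|f\|_{L^p(X;E)}.$$

**Theorem 2.** Let $1<p<\infty$, let $E$ be a mixed space, and let $f\in L^p(X;E)$.

(a) We have $\|\sup_N|\mathbf A_Nf|\|_{L^p(X;E)}\lesssim\|f\|_{L^p(X;E)}$.

(b) Let $\tau>1$ and write $\tau^j=(\tau^{j_1},\dots,\tau^{j_k})$. Uniformly over sequences $J^0<J^1<\cdots$ in $\mathbb N_0^k$,
$$\Big\|\Big(\sum_i\sup_{J^i\le j<J^{i+1}}|\mathbf A_{\tau^j}f-\mathbf A_{\tau^{J^i}}f|^2\Big)^{1/2}\Big\|_{L^p(X;E)}\lesssim_\tau\|f\|_{L^p(X;E)}.$$

(c) $\mathbf A_Nf$ converges almost everywhere and in norm as $\min_iN_i\to\infty$.

Inequalities between vectors are meant in every coordinate. All constants are independent of the system and of the coefficients of $P$.

### Previous results and what is new

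*Vector-valued bounds.* Mehlhop [Me] proved Theorem 1 for $E=\ell^2$ and $\sigma=1$, extending the integer case of Mirek, Stein and Trojan [MST]. Interpolation with the case $r=p$ gives $E=\ell^r$ for $2p/(p+1)<r<2p$. For $\mathcal A_t$, positivity removes the upper restriction. Sparse bounds give vector-valued estimates for particular one-dimensional sequences: squares [HLY], primes [HKLY] and prime squares [Mo].

Theorem 1 gives all $1<r<\infty$ for all polynomial maps. To my knowledge this is new even for Bourgain's polynomial averages over the integers [B]. The range is optimal: $p=1$ and $r=1$ fail for the Hardy–Littlewood maximal function, and $r=\infty$ fails for the Hilbert transform.

*Several parameters.* Hejna-Łyżwa, Kim, Langowski, Mirek, Song and Wright [HKLMSW], following [BMSW], proved Theorem 2 for $w\equiv1$ and $E=\mathbb C$. This solved the multi-parameter Bellow–Furstenberg problem. Along primes, [Me] treats compositions of one-parameter averages. For those compositions its oscillation inequality allows all real parameters, whereas (b) is lacunary, as in [HKLMSW].

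Theorem 2 extends [HKLMSW] both to primes and to vector-valued functions, and the proof does not use their theorem. In particular, (c) solves the multi-parameter Bellow–Furstenberg problem along the primes.

*The multiplier theorem.* The Ionescu–Wainger theorem [IW] and its refinements [MSZ, Ta, KMPWW, KMSZ] concern scalar or Hilbert-valued functions. Theorem 3 below covers all mixed spaces.

## 2. Conventions

Let $\Gamma=\{0,\dots,d\}^k\setminus\{0\}$ and $\mathcal Q(n)=(n^\gamma)_{\gamma\in\Gamma}$. The map $P$ is an integer linear image of $\mathcal Q$. By Calderón transference [C], it suffices to prove the inequalities on $\mathbb Z^\Gamma$, with $f(x+\mathcal Q(n))$ in place of $f(T^{P(n)}x)$. By monotone convergence we take $E$ finite-dimensional. Constants will depend on its exponents but not on its dimension.

Write $e(x)=e^{2\pi ix}$, and identify multipliers with their operators. For a countable family $a=(a_u)$ of multipliers, let $[a]_{p,E}$ be the norm of $f\mapsto\sup_u|a_uf|$ on $\ell^p(\mathbb Z^\nu;E)$ or $L^p(\mathbb R^\nu;E)$, as appropriate. Put $[a]_2=[a]_{2,\mathbb C}$, so that $\sup_u\|a_u\|_\infty\le[a]_2$.

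Given $(p,E)$, choose $\kappa>0$ small, and define $(p_0,E_0)$ by $1/p=(1-\kappa)/p_0+\kappa/2$ and likewise for each $r_i$. The new exponents lie in $(1,\infty)$, and the mixed-norm Riesz–Thorin theorem gives
$$[a]_{p,E}\le[a]_{p_0,E_0}^{1-\kappa}[a]_2^\kappa.\tag{1}$$

We use two more standard facts. The Hardy–Littlewood maximal operator is bounded on $\ell^p(\mathbb Z;E)$ [RdF]. By Khintchine's inequality, a uniform bound for the operators $\sum\pm a_u$ implies a bound for $(\sum|a_uf|^2)^{1/2}$.

## 3. A mixed-norm Ionescu–Wainger theorem

Fix $K\in\mathbb N$. Throughout, $\lambda\ge\lambda_0$ are powers of $2$, and $\lambda_0$ is large in terms of all fixed parameters. Implicit constants may depend on $K$, but never on $\lambda$.

Let $Q=\operatorname{lcm}(1,\dots,\lambda^K)$. Let $\Sigma_\lambda\subset\mathbb T$ consist of the reduced fractions $a/q$ such that $q\mid Q$ and $q$ has at most $4K$ distinct prime factors exceeding $\lambda^{1/4}$. These sets increase with $\lambda$ and contain every fraction with denominator at most $\lambda^K$. Their denominators are at most $\lambda^{K(\lambda^{1/4}+4K)}\le e^{\lambda^{1/3}}$.

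**Theorem 3.** Let $1<p<\infty$ and let $E$ be a mixed space. Let $m$ be a multiplier on $\mathbb R^\nu$ supported in $|\xi|_\infty\le e^{-\sqrt\lambda}$. Let $g$ be the Fourier transform of a probability measure on $(\mathbb Z/Q)^\nu$. Then
$$\Big[\sum_{\alpha\in\Sigma_\lambda^\nu}g(\alpha)\,m(\cdot-\alpha)\Big]_{p,E}\lesssim[m]_{p,E}.$$

We use Tao's sampling framework [Ta]. The new step is to prove a scalar sampling inequality for exponents below $1$ and to reduce every mixed norm to it.

### 3.1. Limited independence

Let $\prod_{i\in V}Y_i$ be a finite product of finite sets with the uniform measure. Write $\mathbb E_A$ for conditional expectation given $x_A=(x_i)_{i\in A}$. A function has *degree at most $D$* if it is a sum of functions of at most $D$ coordinates each.

The next lemma is a Johnson–Schechtman decomposition of the kind studied by Rzeszut [Rz]. We give a direct proof.

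**Lemma 4.** Let $0<t<1$. For each $S\subset V$ with $|S|=D$, let $h_S\ge0$ be a function of $x_S$. There are functions $a_S$ of $x_S$, whose values are subsets of $S$, such that
$$W_A:=\sum_{S\supset A}\mathbb E_A[h_S1_{a_S=A}]\qquad\text{satisfy}\qquad\sum_A\mathbb EW_A^t\lesssim_{D,t}\mathbb E\Big(\sum_Sh_S\Big)^t.$$

*Proof.* Among the finitely many choices of $(a_S)$, take one minimizing $\Lambda=\sum_A\mathbb EW_A^t$. Put $v_S=W_{a_S}$. This is a function of $x_S$, positive wherever $h_S>0$. Writing $W_A^t=W_A^{t-1}W_A$ gives
$$\Lambda=\sum_S\mathbb E[h_Sv_S^{t-1}].\tag{2}$$
For $y>0$ let $h_S^y=h_S1_{v_S\le y}$ and $U_B=\sum_{S\supset B}\mathbb E_Bh_S^y$. We claim that $U_B\le t^{-1/(1-t)}y$.

Fix $B$ and a value $b$ of $x_B$. Change $a_S(x_S)$ to $B$ whenever $S\supset B$, $x_B=b$ and $v_S(x_S)\le y$. This subtracts
$$R_A=\sum_{S\supset A\cup B}\mathbb E_A[h_S^y1_{a_S=A}1_{x_B=b}]$$
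from each $W_A$, and then adds $U_B(b)1_{x_B=b}$ to $W_B$.

Where $R_A>0$ we have $W_A\le y$, so concavity gives $(W_A-R_A)^t\le W_A^t-ty^{t-1}R_A$. Also $\sum_A\mathbb ER_A=\Pr(x_B=b)\,U_B(b)$. Minimality and the subadditivity of $z^t$ now give
$$0\le U_B(b)^t-ty^{t-1}U_B(b),$$
which proves the claim.

Let $Z=\sum h_S$ and $Z_y=\sum h_S^y$. Independence gives $\mathbb E[h_S^yh_{S'}^y]=\mathbb E[h_S^y\,\mathbb E_{S\cap S'}h_{S'}^y]$. Hence
$$\mathbb EZ_y^2\le\sum_S\mathbb E\Big[h_S^y\sum_{B\subset S}U_B\Big]\le Cy\,\mathbb EZ_y.$$
Since $\min(z,M)\ge z-z^2/M$ and $Z\ge Z_y$, we obtain $\mathbb E\min(Z,2Cy)\ge\frac12\mathbb EZ_y$. Integrate against $y^{t-2}dy$ on $(0,\infty)$. The left side becomes a constant multiple of $\mathbb EZ^t$. By (2), the right side becomes a constant multiple of $\Lambda$. ∎

**Lemma 5.** Let $\mu$ be a probability measure whose marginal on every set of at most $2D$ coordinates is uniform. If $F$ has degree at most $D$ and $0<\theta\le1$, then
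$$\mathbb E_\mu|F|^\theta\lesssim_{D,\theta}\mathbb E|F|^\theta.$$

*Proof.* We induct on $D$; the case $D=0$ is trivial. Write $F=\sum_{|S|=D}F_S(x_S)$ modulo terms of lower degree.

Take independent uniform $x,x'$ and independent random signs $\varepsilon_i$. Put $z_i=x_i$ if $\varepsilon_i=1$, and $z_i=x_i'$ otherwise. Then $z$ is uniform, and $F(z)$ is a multilinear polynomial of degree at most $D$ in the signs. For $|S|=D$, its coefficient of $\prod_{i\in S}\varepsilon_i$ is $2^{-D}g_S$, where
$$g_S=\sum_{B\subset S}(-1)^{|S\setminus B|}F_S(x_B,x'_{S\setminus B}).$$
By Bonami's inequality, the $L^2$ and $L^\theta$ norms of such polynomials are comparable [O, Ch. 9]. We may therefore fix $x'$ so that
$$\mathbb E\Big(\sum_S|g_S|^2\Big)^{\theta/2}\lesssim\mathbb E|F|^\theta.$$

Apply Lemma 4 with $h_S=|g_S|^2$ and $t=\theta/2$. Set
$$G_A=\sum_{S\supset A}\ \prod_{i\in S\setminus A}(I-\mathbb E_{V\setminus\{i\}})\,[g_S1_{a_S=A}],\qquad G=\sum_AG_A.$$
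Then $F-G$ has degree less than $D$. The summands of $G_A$ are orthogonal conditionally on $x_A$, so $\mathbb E_A|G_A|^2\le W_A$. Each term in the expansion of $|G_A|^2$ involves at most $2D$ coordinates, including those in $A$. Thus the same conditional bound holds under $\mu$. Subadditivity and Jensen's inequality give
$$\mathbb E_\mu|G|^\theta\le\sum_A\mathbb EW_A^{\theta/2}\lesssim\mathbb E|F|^\theta.$$
This also applies to the uniform measure, so $\mathbb E|F-G|^\theta\lesssim\mathbb E|F|^\theta$. The induction hypothesis for $F-G$ finishes the proof. ∎

### 3.2. Reduction of mixed norms to scalars

**Lemma 6.** For every mixed space $E$ and $p>0$ there is $n\in\mathbb N$, depending only on the exponents, with the following property. We have $\theta=p/n\le1$, and there is a homogeneous polynomial $\mathsf P$ of degree $n$ on $E$, with coefficients in some space $L^\theta$, such that
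$$\|x\|_E^p=\int|\mathsf P(x)|^\theta.$$

*Proof.* Call $(n,\theta)$, with $\theta\le1$, admissible for $E$ if some such polynomial satisfies $\|\mathsf P(x)\|_\theta=\|x\|_E^n$. The pair $(1,1)$ is admissible for $\mathbb C$.

Tensor powers allow us to replace $n$ by any multiple. We may also decrease $\theta$. Indeed, for $\theta'<\theta$, integration against an isotropic complex $\theta$-stable random measure embeds $L^\theta$ in $L^{\theta'}$ complex-linearly and isometrically [ST, Ch. 6].

Hence, if $E$ has an admissible pair, then for every $r>0$ it has one with $n\theta=r$. For that pair, the direct sum $(x_i)\mapsto(\mathsf P(x_i))_i$ shows admissibility for $\ell^r(E)$. Induct on the number of exponents, and finally take $r=p$. ∎

### 3.3. Proof of Theorem 3

Put $\epsilon=e^{-\sqrt\lambda}$. Give $\mathbb G=\mathbb R\times\mathbb Z/Q$ the product of Lebesgue measure and the uniform probability measure. Write
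$$\mathbb Z/Q=\mathbb Z/Q_0\times\prod_{i\in V}\mathbb Z/q_i,$$
where the $q_i$ are powers of the distinct primes exceeding $\lambda^{1/4}$, and $Q_0\le\lambda^{K\lambda^{1/4}}$.

**Step 1: sampling.** Let $F(x,y)=\sum_{\alpha\in\Sigma_\lambda^\nu}F_\alpha(x)e(\alpha\cdot y)$, where the $F_\alpha$ are bounded and $E$-valued, with spectrum in $[-2\epsilon,2\epsilon]^\nu$. We show that
$$\sum_{v\in\mathbb Z^\nu}\|F(v,v)\|_E^p\lesssim\int_{\mathbb G^\nu}\|F\|_E^p.\tag{3}$$
Treating one coordinate at a time, we may assume $\nu=1$. By Lemma 6 and Fubini's theorem, it suffices to prove
$$\sum_v|f(v,v)|^\theta\lesssim\int_{\mathbb G}|f|^\theta$$
when $f$ is a scalar polynomial of degree $n$ in the components of $F$. Such an $f$ has $x$-spectrum in $[-\frac1{4L},\frac1{4L}]$, where $L=1/(8n\epsilon)$. For fixed $x$ and fixed $y\bmod Q_0$, it has degree at most $D=4Kn$ in the coordinates indexed by $V$.

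Choose a Schwartz function $\chi\ge1_{[0,1]}$ with $\operatorname{supp}\hat\chi\subset(-1,1)$. By Poisson summation, the weight $\chi((v-a)/L)$ on $\mathbb Z$ has mass $L\hat\chi(0)$ and is exactly equidistributed modulo every $q\le L$. Since $Q_0\lambda^{2DK}\le L$, Lemma 5 applies in each residue class modulo $Q_0$. Thus, for every $x$ and every interval $I$ of length $L$,
$$\sum_{v\in I}|f(x,v)|^\theta\lesssim L\,\mathbb E_y|f(x,y)|^\theta.$$

Let $\varphi$ be a Schwartz function with $\hat\varphi=1$ near $[-\frac14,\frac14]$ and $\operatorname{supp}\hat\varphi\subset(-\frac12,\frac12)$. For every real $u$, Shannon's formula gives
$$f(v,v)=\sum_{b\in\mathbb Z}f(u+Lb,v)\,\varphi\Big(\frac{v-u}L-b\Big).$$
Since $\theta\le1$ and $\varphi$ decays rapidly,
$$\sum_v|f(v,v)|^\theta\lesssim L\sum_b\mathbb E_y|f(u+Lb,y)|^\theta.$$
Averaging over $u\in[0,L]$ proves (3).

**Step 2: the projection onto $\Sigma_\lambda$ is bounded on $L^p(\mathbb Z/Q;E)$.** We use the semigroup argument of [Pi]. Let $o(\alpha)$ count the primes exceeding $\lambda^{1/4}$ that divide the denominator of $\alpha$. Let $\mathcal T_z$ have multiplier $e^{-z\,o(\alpha)}$.

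For $z>0$, $\mathcal T_z$ is convolution with a probability measure. For $\Re z\ge0$, it is a contraction on $L^2$. Apply Stein interpolation to $\zeta\mapsto\mathcal T_{a\exp(ib\zeta)}$, with $a>0$ and $|b|\le\pi/2$. It shows that $\mathcal T_z$ is a contraction on $L^p(E)$ when $|\arg z|\le\kappa\pi/2$.

Fix $a$ so that $a+i[-\pi,\pi]$ lies in this sector. The projection onto $\{o(\alpha)=j\}$ is
$$\frac1{2\pi}\int_{-\pi}^\pi e^{j(a+iy)}\mathcal T_{a+iy}\,dy,$$
which has norm at most $e^{aj}$. Sum over $j\le4K$.

**Step 3: factorization.** Take a standard real bump $\eta$ equal to $1$ on $[-\epsilon,\epsilon]^\nu$ and supported in the double of that cube. Let $U$ apply the multiplier $\eta\otimes1_{\Sigma_\lambda^\nu}$ on $\mathbb G^\nu$ and then restrict to the points $(v,v)$.

By Steps 1 and 2, $U:L^p(\mathbb G^\nu;E)\to\ell^p(\mathbb Z^\nu;E)$ is bounded. The same holds for $(p',E^*)$, so $U^*:\ell^p(E)\to L^p(E)$ is bounded. Moreover,
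$$\widehat{UF}(\alpha+\zeta)=\eta(\zeta)\hat F(\zeta,\alpha),\qquad\widehat{U^*f}(\zeta,\alpha)=\eta(\zeta)\hat f(\alpha+\zeta)$$
for $\alpha\in\Sigma_\lambda^\nu$ and $|\zeta|_\infty\le2\epsilon$, and both transforms vanish elsewhere. The operator in the theorem is therefore $U(m\otimes g)U^*$. The middle factor has norm at most $[m]_{p,E}$. ∎

## 4. Multi-frequency cutoffs

Fix $\tau>1$.

**Lemma 7.** Let $\delta_s\xi=(\tau^{sa_i}\xi_i)_i$ with $a_i\ge1$, and let $\psi\in C_c^\infty(\mathbb R^\nu\setminus\{0\})$. For $u\in\mathbb Z$, let $\mu_u$ be a measure of total variation at most $C$, supported in $\delta_u[-C,C]^\nu$. Then, for real $l$,
$$\Big[\sum_u\hat\mu_u\cdot(\psi\circ\delta_{u-l})\Big]_{p,E}\lesssim1+|l|.$$

*Proof.* The multiplier is bounded. Let $k_u$ be the kernel of its $u$th term, and let $\rho(x)=\max|x_i|^{1/a_i}$. If $\rho(y)=\tau^v$, then
$$\int_{\rho(x)>2\rho(y)}|k_u(x-y)-k_u(x)|\,dx\lesssim\min(1,\tau^{v-u+l},\tau^{u-v+|l|}).$$
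The second bound follows from smoothness, and the third from $\int\rho|k_u|\lesssim\tau^u+\tau^{u-l}$. So Hörmander's condition holds with constant $O(1+|l|)$.

By the Banach-valued Calderón–Zygmund theorem [St, Ch. I], a bound on $L^r(Y)$ for one $r$ extends to all $r\in(1,\infty)$. By Fubini's theorem, a bound on $L^r(Y)$ gives one on $L^r(\ell^r(Y))$. Alternate these two facts, starting from $L^2(\mathbb C)$. ∎

Let $\mathbb I=\frac13\mathbb Z$. Fix a smooth even $\phi:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes for $|x|\ge\tau^{1/3}$. For a finite nonempty $\mathcal R\subset\mathbb Q/\mathbb Z$ and $s\in\mathbb I$, put
$$\pi_s^{\mathcal R}(x)=\phi(\tau^s\operatorname{dist}(x,\mathcal R)).$$
Then $\pi_s\pi_{s'}=\pi_s$ for $s>s'$. For $s\in\mathbb I^\Gamma$ put
$$\phi_s(\xi)=\prod_\gamma\phi(\tau^{s_\gamma}\xi_\gamma),\qquad\Pi_s(\xi)=\prod_\gamma\pi^{\Sigma_\lambda}_{s_\gamma}(\xi_\gamma).$$
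Scalars are identified with constant vectors. If $s\ge\lambda/2$, then $\Pi_s=\sum_{\alpha\in\Sigma_\lambda^\Gamma}\phi_s(\cdot-\alpha)$, and the summands have disjoint supports.

**Lemma 8.**

(i) Let $\mathcal R$ have common denominator $q$, and let $\gamma\in\Gamma$. For every family $b$ of multipliers on $\mathbb T^\Gamma$,
$$\big[(1_{\operatorname{dist}(\xi_\gamma,\mathcal R)\le\tau^{-s}}\,b_u)_{s\in\mathbb Z,\,u}\big]_2\lesssim\log\log(10q)\,[b]_2.$$

(ii) We have $[(\Pi_s)_{s\ge\lambda/2}]_{p,E}\lesssim(\log\lambda)^{|\Gamma|}$. The same holds if some factors of $\Pi_s$ are omitted.

(iii) If $s^0\ge3\lambda/4$ and $s^{i+1}\ge s^i+1$, then
$$\Big\|\Big(\sum_i\sup_{s^i\le s\le s^{i+1}-1}|(\Pi_s-\Pi_{s^i})f|^2\Big)^{1/2}\Big\|_{\ell^p(E)}\lesssim(\log\lambda)^{2|\Gamma|}\|f\|_{\ell^p(E)}.$$

*Proof.* As in [MST], we use periodicity at large scales and the Rademacher–Menshov argument at small scales. Write $\pi_s=\pi_s^{\mathcal R}(\xi_\gamma)$, and take an integer $S$ with $\tau^{S-1}\ge2q$.

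For $s>S$ we have $\pi_s=\pi_S\,\phi(\tau^s\operatorname{dist}(\xi_\gamma,q^{-1}\mathbb Z))$. The last factor has kernel $q\tau^{-s}\check\phi(\tau^{-s}v)1_{q\mid v}$. It is dominated by the Hardy–Littlewood operator $M_q$ along $q\mathbb Z$ in the coordinate $\gamma$.

For $s_0\le s\le S$, split $[s,S]$ into dyadic intervals of the grid $\mathbb I$, with at most two of each length. Let $\pi_I$ be the increment of $\pi_s$ over $I$. We obtain
$$\sup_{s\ge s_0,\,u}|\pi_sb_uf|\lesssim M_q\big(\sup_u|b_u\pi_Sf|\big)+\sum_{2^h\le3S}\Big(\sum_{\substack{I\subset[s_0,S]\\|I|=2^h/3}}\sup_u|b_u\pi_If|^2\Big)^{1/2}.\tag{4}$$

For (i), take $s_0=0$ and $S\lesssim\log(10q)$; note that $\pi_s=1$ for $s\le0$. At each level, $\sum_I|\pi_I|^2\le1$. So (4) and Plancherel's theorem give (i) for the smooth cutoffs. The differences between the sharp and smooth cutoffs have disjoint supports as $s$ varies, so one more square sum handles them.

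For (ii), take $\mathcal R=\Sigma_\lambda$, $q=Q$, $s_0=\lambda/2$, and $S\ge\lambda$ with $\log S\lesssim\log\lambda$. The operator $\pi_S$ is bounded by Theorem 3. For non-overlapping intervals $I\subset[\lambda/2,\infty)$ with endpoints in $\mathbb I$, the sums $\sum\pm\pi_I$ are bounded by Theorem 3 and Lemma 7, applied with multiples of the Dirac mass at $0$. Therefore
$$\Big\|\Big(\sum_I|\pi_If|^2\Big)^{1/2}\Big\|_{\ell^p(E)}\lesssim\|f\|_{\ell^p(E)}.\tag{5}$$
Now (4) gives $[(\pi_sb_u)]_{p,E}\lesssim\log\lambda\,[b]_{p,E(\ell^2)}$. Since $E(\ell^2)$ is a mixed space, we can iterate over $\gamma$.

For (iii), put $\Delta_i=\Pi_{s^i-1/3}-\Pi_{s^{i+1}-1/3}$. In the $i$th supremum, $\Pi_s-\Pi_{s^i}=(\Pi_s-\Pi_{s^i})\Delta_i$. By (ii) for $E(\ell^2)$, it remains to bound $(\sum|\Delta_if|^2)^{1/2}$. Telescope $\Delta_i$ one coordinate at a time, and apply (ii) and (5). ∎

## 5. Exponential sums

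Let $\omega_i$ be the probability measure on $[1,N_i]\cap\mathbb Z$ proportional to $w_i$. The multiplier of $\mathbf A_N$ is
$$m_N(\xi)=\sum_n\omega_1(n_1)\cdots\omega_k(n_k)\,e(\xi\cdot\mathcal Q(n)).$$
Put $\Phi(\xi)=\int_{[0,1]^k}e(\xi\cdot\mathcal Q(x))\,dx$ and $\Phi_N(\xi)=\Phi((N^\gamma\xi_\gamma)_\gamma)$.

For rational $\alpha\in\mathbb T^\Gamma$, let $q(\alpha)$ be its least common denominator. Let $G(\alpha)$ be the mean of $e(\alpha\cdot\mathcal Q(r))$, where $r_i$ ranges over $\mathbb Z/q$ if $w_i=1$ and over $(\mathbb Z/q)^\times$ otherwise. Every multiple $q$ of $q(\alpha)$ gives the same value, so Theorem 3 applies with $g=G$. Define
$$\mathfrak M_N(R)=\{\alpha+\zeta:\ q(\alpha)\le R,\ |\zeta_\gamma|\le RN^{-\gamma}\text{ for all }\gamma\}.$$

We use three known facts.

**(N1)** For some $c=c(k,d)\in(0,1)$, we have $|G(\alpha)|\lesssim q(\alpha)^{-c}$ [Tr, Theorem 3] and $|\Phi(\xi)|\lesssim|\xi|^{-c}$ (van der Corput's lemma).

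**(N2)** Let $k=1$. For every $A$ there is $A'$ such that, for large $N$, the inequality $|m_N(\xi)|\ge(\log N)^{-A}$ implies $\xi\in\mathfrak M_N((\log N)^{A'})$. This is the Weyl–Vinogradov–Hua estimate [Tr, Theorem 1], combined with Dirichlet's approximation theorem and partial summation.

**(N3)** If $\min\log N_i\ge\sqrt\lambda$ and $\alpha+\zeta\in\mathfrak M_N(\lambda^A)$ as above, then
$$m_N(\alpha+\zeta)=G(\alpha)\Phi_N(\zeta)+O_A(\lambda^{-A}).$$
This follows from the Siegel–Walfisz theorem and partial summation, one variable at a time. In the $i$th step, the modulus and the derivative of the rescaled phase are both $O((\log N_i)^{2A})$.

The next lemma needs no comparability between the $N_i$.

**Lemma 9.** For every $A$ there is $A'$ such that, if $\min\log N_i\ge\sqrt\lambda$ and $|m_N(\xi)|\ge\lambda^{-A}$, then $\xi\in\mathfrak M_N(\lambda^{A'})$.

*Proof.* Write $a\lessapprox b$ for $a\le\lambda^{O_A(1)}b$, and $\|\cdot\|$ for distance to $\mathbb Z$. For $k=1$, apply (N2), and then (N3) with $(\log N)^2$ in place of $\lambda$. This gives $|G(\alpha)\Phi_N(\zeta)|\gtrapprox1$, and (N1) concludes.

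We next prove a weighted form of [GT, Lemma 4.5].

*Claim.* Let $g(n)=\sum_{l=0}^dg_ln^l$ be real, and let $\epsilon\le e^{-\sqrt\lambda/2}$. Suppose that $\|g(n)\|\le\epsilon$ on a set of $\omega_i$-measure $\gtrapprox1$. Then some positive integer $q\lessapprox1$ satisfies $\|qg_l\|\lessapprox\epsilon N_i^{-l}$ for $0\le l\le d$.

Indeed, the Erdős–Turán inequality gives an integer $1\le h\lessapprox1$ with $|\sum\omega_i(n)e(hg(n))|\gtrapprox1$. By the case $k=1$, there is $q\lessapprox1$ with $\|qg_l\|\lessapprox N_i^{-l}$ for $l\ge1$. Let $\tilde g$ be $qg$ with its coefficients reduced modulo $1$ to $[-\frac12,\frac12]$. Then $|\tilde g|\lessapprox1$ on $[0,N_i]$.

Each set $\{|\tilde g-z|\le q\epsilon\}$ is a union of at most $d$ intervals. By pigeonholing, for some integer $z$, one such interval in $[0,N_i]$ has $\omega_i$-measure $\gtrapprox1$. By the prime number theorem with its classical error term, its length is $\gtrapprox N_i$. Lagrange interpolation on this interval bounds the $l$th coefficient of $\tilde g-z$ by $\lessapprox\epsilon N_i^{-l}$. This proves the claim.

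For general $k$, fix $i$ and write $\xi\cdot\mathcal Q(n)=\sum_lg_l(n')n_i^l$, where $n'$ denotes the other variables. The average over $n_i$ has modulus $\gtrapprox1$ on a set of $n'$ of measure $\gtrapprox1$. By the case $k=1$ and pigeonholing, a single $q\lessapprox1$ satisfies
$$\|qg_l(n')\|\lessapprox N_i^{-l}\qquad(1\le l\le d)$$
on a set of measure $\gtrapprox1$.

Apply the claim in each remaining variable in turn, using Fubini's theorem and pigeonholing the new denominator each time. This gives $q'\lessapprox1$ with $\|q'\xi_\gamma\|\lessapprox N^{-\gamma}$ whenever $\gamma_i\ge1$. Finally, multiply the denominators obtained for $i=1,\dots,k$. ∎

Put $\eta_\lambda=\phi_{\lambda/2}$ and
$$\mathcal L_\lambda m=\sum_{\alpha\in\Sigma_\lambda^\Gamma}G(\alpha)\,(m\eta_\lambda)(\cdot-\alpha).$$
Theorem 3 gives $[\mathcal L_\lambda m]_{p,E}\lesssim[m]_{p,E}$. For every $A$ and all $K\ge K_0(A)$,
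$$\|m_N-\mathcal L_\lambda\Phi_N\|_\infty\lesssim\lambda^{-A}\qquad\text{if }\min N_i\ge\tau^{3\lambda/4}.\tag{6}$$
To see this, take $A'\ge A/c$ as in Lemma 9, and take $K\ge A'$. On $\mathfrak M_N(\lambda^{A'})$, use (N3). Outside that set, both terms are $O(\lambda^{-A})$ by Lemma 9 and (N1).

## 6. The major arc model

For $j\in\mathbb N_0^k$, write $m_j=m_{\tau^j}$ and $t(j)=(j\cdot\gamma)_{\gamma\in\Gamma}$. For $u\in\mathbb Z^\Gamma$, write $\tau^u\xi=(\tau^{u_\gamma}\xi_\gamma)_\gamma$. In the spirit of Ricci and Stein [RS], consider the mixed difference
$$\Phi^\Delta(\xi)=\int_{[0,1]^k}\prod_\gamma\big(e(\xi_\gamma x^\gamma)-e(\tau\xi_\gamma x^\gamma)\big)\,dx.$$
It satisfies $|\Phi^\Delta(\xi)|\lesssim\min(\min_\gamma|\xi_\gamma|,|\xi|^{-c})$. Telescoping gives $\Phi(\tau^t\xi)=\sum_{u\ge t}\Phi^\Delta(\tau^u\xi)$ when all $\xi_\gamma\ne0$.

For $s\in\mathbb I^\Gamma$ let
$$\psi_s(\xi)=\prod_\gamma\big(\phi(\tau^{s_\gamma+1/3}\xi_\gamma)-\phi(\tau^{s_\gamma+2/3}\xi_\gamma)\big).$$
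Then $\sum_s\psi_s=1$ almost everywhere, and $\phi_t\psi_u=1_{u\ge t}\psi_u$ when $u-t\in\mathbb Z^\Gamma$. Hence, almost everywhere,
$$\Phi_{\tau^j}=\sum_{l\in\mathbb I^\Gamma}c_l\,\phi_{t(j)-l},\qquad c_l(\xi)=\sum_{u\in\mathbb Z^\Gamma}\Phi^\Delta(\tau^u\xi)\,\psi_{u-l}(\xi).\tag{7}$$

With $|l|=\max|l_\gamma|$, we have $\|c_l\|_\infty\lesssim\tau^{-c|l|}$. Also, $c_l$ is an average over $x$ of tensor products of one-dimensional multipliers covered by Lemma 7. Its norm is therefore $O((1+|l|)^{|\Gamma|})$ on every $L^p(E)$. By (1), for each $(p,E)$ there is $c'>0$ with
$$[c_l]_{p,E}\lesssim\tau^{-c'|l|}.\tag{8}$$

For $j\ge\lambda$ define
$$B_j^\lambda=\sum_{|l|\le\lambda/4}\mathcal L_\lambda(c_l\phi_{t(j)-l})=\sum_{|l|\le\lambda/4}\Pi_{t(j)-l}\,\mathcal L_\lambda c_l.\tag{9}$$
By (6)–(8) and Lemma 8(ii), for $K\ge K_0(A)$,
$$\sup_{j\ge\lambda}\|m_j-B_j^\lambda\|_\infty\lesssim\lambda^{-A},\qquad[B^\lambda]_{p,E}\lesssim(\log\lambda)^{|\Gamma|}.\tag{10}$$

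Put $D_j^{\lambda_0}=B_j^{\lambda_0}$. For $\lambda>\lambda_0$ and $j\ge\lambda$, put $D_j^\lambda=B_j^\lambda-B_j^{\lambda/2}$. Then
$$D_j^\lambda=\sum_{|l|\le\lambda/4}\Pi_{t(j)-l}W_l^\lambda,\qquad W_l^\lambda=\mathcal L_\lambda c_l-1_{|l|\le\lambda/8}\,\mathcal L_{\lambda/2}(c_l\eta_\lambda),\tag{11}$$
where the last term is omitted for $\lambda=\lambda_0$.

If $\lambda>\lambda_0$ and $|l|\le\lambda/8$, then $W_l^\lambda$ involves only $\alpha\notin\Sigma_{\lambda/2}^\Gamma$. For these, $|G(\alpha)|\lesssim\lambda^{-cK}$. We interpolate this gain with Theorem 3, and use (8) for the remaining $l$. The result is
$$\sum_l\|W_l^\lambda\|_\infty\lesssim\lambda^{-cK},\qquad\sum_l[W_l^\lambda]_{p,E}\lesssim\lambda^{-c\kappa K}.\tag{12}$$

## 7. A maximal estimate for the error

**Proposition 10.** For every $A>0$ and all sufficiently large $K$,
$$[(m_j-B_j^\lambda)_{j\ge\lambda}]_2\lesssim\lambda^{-A}.$$

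*Proof.* By (11), (12) and Lemma 8, $[D^\lambda]_2\lesssim\lambda^{-cK}(\log\lambda)^{|\Gamma|}$. Telescoping in $\lambda$, it suffices to treat $\lambda\le\min j<2\lambda$. At the cost of a factor $k\lambda$, we may fix one coordinate, say $j_1\in[\lambda,2\lambda)$. Since $A$ is arbitrary, a bound $O(\lambda^{3|\Gamma|-A})$ is then enough.

For $k=1$, this follows from (10). Let $k\ge2$, and assume the proposition for $k-1$. Primed symbols refer to the last $k-1$ variables.

**Step 1: freezing a variable.** Write $\gamma=(i,\beta)$ with $\beta\in\Gamma'\cup\{0\}$. Put $g_\beta(n)=\sum_i\xi_{(i,\beta)}n^i$ and $\zeta_n=(g_\beta(n))_{\beta\in\Gamma'}$. Then
$$m_j(\xi)=\sum_n\omega_1(n)\,e(g_0(n))\,m'_{j'}(\zeta_n).\tag{13}$$
For fixed $n$, replacing each $\xi_{(0,\beta)}$ by $g_\beta(n)$ is an automorphism of $\mathbb T^\Gamma$. So composition with $\xi\mapsto\zeta_n$ preserves the norms $[\cdot]_{p,E}$. By induction, replacing $m'_{j'}$ by $B'^\lambda_{j'}$ in (13) costs $O(\lambda^{-A})$ in $[\cdot]_2$.

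**Step 2: removing exceptional terms.** Let $H=\tau^{(d+1)^2\lambda}$, and let $\mathcal R\supset\Sigma_\lambda$ be the set of fractions with denominator at most $H$. Ignore the null set where some $\xi_\gamma$ is rational. Put
$$\Delta_\beta=\max_i\operatorname{dist}(\xi_{(i,\beta)},\mathcal R).$$
Call $n\in[1,\tau^{j_1}]$ *exceptional for $\xi$* if $\operatorname{dist}(g_\beta(n),\Sigma_\lambda)<\Delta_\beta/H$ for some $\beta\in\Gamma'$.

Each $\beta$ accounts for at most $d$ exceptional values. Otherwise, invert the Vandermonde system at $d+1$ of them. Its determinant and cofactors are integers of size $O(\tau^{d(d+1)\lambda})$. The $d+1$ nearby fractions have a common denominator at most $e^{(d+1)\lambda^{1/3}}$. So every $\xi_{(i,\beta)}$ would be at distance less than $\Delta_\beta$ from $\mathcal R$, a contradiction.

Let $Z_n$ be the set of $\xi$ for which $n$ is exceptional. We have shown that $\sum_n1_{Z_n}\le d|\Gamma'|$. Define
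$$\tilde m_j(\xi)=\sum_n\omega_1(n)\,1_{\xi\notin Z_n}\,e(g_0(n))\,B'^\lambda_{j'}(\zeta_n).$$
By (10) and Cauchy–Schwarz, the maximal function of the removed terms has $\ell^2$ norm
$$\lesssim(\log\lambda)^{|\Gamma|}\sum_n\omega_1(n)\|1_{Z_n}\hat f\|_2\lesssim(\log\lambda)^{|\Gamma|}(\max\omega_1)^{1/2}\|f\|_2.$$
Since $\max\omega_1\lesssim\lambda\tau^{-\lambda}$, we get $[(m_j-\tilde m_j)_j]_2\lesssim\lambda^{-A}$.

It remains to estimate $a_j=\tilde m_j-B_j^\lambda$. The last bound and (10) give
$$\sup_j\|a_j\|_\infty\lesssim\lambda^{-A}.\tag{14}$$

**Step 3: for each $\xi$, $a_j(\xi)$ takes few values.** Let $\sigma_\gamma=\lfloor-\log_\tau\operatorname{dist}(\xi_\gamma,\mathcal R)\rfloor$. Let $L=C\lambda$, with $C$ a large integer depending on $d$. Write $\langle x\rangle$ for the point of $[-L,L]$ nearest to $x$. Define the *type* of $j$ at $\xi$ to be
$$\big(\langle t_\gamma(j)\rangle,\ \langle t_\gamma(j)-\sigma_\gamma\rangle\big)_{\gamma\in\Gamma}.$$
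We claim that, for fixed $\xi$, the type determines $a_j(\xi)$.

By (9), $j'$ enters $a_j$ only through factors
$$\phi(\tau^{t_\gamma(j)-l}\rho),\qquad\rho=\operatorname{dist}(x,\Sigma_\lambda),\qquad|l|\le(2d+1)\lambda,\tag{15}$$
where $l$ and $x$ do not depend on $j'$. In $B_j^\lambda$ we have $x=\xi_\gamma$. In $\tilde m_j$ we have $x=g_\beta(n)$ with $n$ not exceptional. In that case we choose $\gamma=(i,\beta)$ attaining $\Delta_\beta$, and use $j'\cdot\beta=t_\gamma(j)-ij_1$.

Put $\Delta=\operatorname{dist}(\xi_\gamma,\mathcal R)$. In both cases $\rho\ge\Delta/H$, and $x$ lies within $H\Delta$ of a fraction $r$ with denominator at most $H^{d+1}$. If $\rho>H\Delta$, then $r\notin\Sigma_\lambda$, and so $H^{-d-2}\le\operatorname{dist}(r,\Sigma_\lambda)\le2\rho$. Thus
$$\rho\ge\tfrac12H^{-d-2}\qquad\text{or}\qquad\Delta/H\le\rho\le H\Delta.\tag{16}$$

Suppose two indices have the same type but different values of $t_\gamma$. Then both values are at least $L$. Moreover, the two values of $t_\gamma-\sigma_\gamma$ are either both at least $L$ or both at most $-L$. In the first case of (16), the factor (15) vanishes for both indices. In the second case, it is $0$ for both or $1$ for both. This proves the claim.

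**Step 4: conclusion.** We may now write
$$a_j(\xi)=\sum_va^v(\xi)\,1_{\{j\text{ has type }v\text{ at }\xi\}},$$
where $a^v(\xi)=0$ if the type $v$ does not occur at $\xi$. There are $O(\lambda^{2|\Gamma|})$ types, and $\|a^v\|_\infty\lesssim\lambda^{-A}$ by (14).

Up to a factor $0$ or $1$ that is independent of $\xi$, each indicator is a product over $\gamma$ of differences of functions of the forms $0$, $1$ and $1_{\sigma_\gamma\ge s}$. The last is a sharp cutoff as in Lemma 8(i). Apply that lemma $|\Gamma|$ times with $q=\lfloor H\rfloor!$, for which $\log\log(10q)\lesssim\lambda$. This gives $[a]_2\lesssim\lambda^{3|\Gamma|-A}$. ∎

## 8. Proof of Theorem 2

**(a)** We induct on $k$, for all $(p,E)$ simultaneously. The case $k=0$ is trivial.

By (13) and the induction hypothesis, the family $(m_j)$ with one coordinate fixed has bounded maximal norm. Hence $[(m_j)_{\min j<2\lambda}]_{p,E}\lesssim\lambda$ for all $(p,E)$. Put
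$$R_j^\lambda=(m_j-B_j^\lambda)1_{\lambda\le\min j<2\lambda}.$$
Then $[R^\lambda]_{p_0,E_0}\lesssim\lambda$ by (10). Fix $K$ as in Proposition 10 with $A=3/\kappa$. By (1), $[R^\lambda]_{p,E}\lesssim\lambda^{-2}$. Now decompose
$$m_j=m_j1_{\min j<\lambda_0}+\sum_\lambda R_j^\lambda+\sum_\lambda D_j^\lambda1_{\min j\ge\lambda}.\tag{17}$$
By (11), (12) and Lemma 8(ii), $[D^\lambda]_{p,E}\lesssim\lambda^{-c\kappa K}(\log\lambda)^{|\Gamma|}$. Both series converge, since $\lambda$ runs over powers of $2$. Thus $[(m_j)]_{p,E}\lesssim1$.

Finally, $|\mathbf A_Nf|\lesssim\mathbf A_{2^j}|f|$ when $N\le2^j<2N$. So the case $\tau=2$ proves (a).

**(b)** We use (17) again. Since $\min J^i\ge i$, the oscillation of a family supported on $\{\min j<2\lambda\}$ is at most $2\sqrt{2\lambda}$ times its supremum. This handles the first term and the $R^\lambda$.

For $D_j^\lambda1_{\min j\ge\lambda}$, the indices $i$ with $\min J^{i+1}\le\lambda$ contribute nothing. At most one $i$ has $\min J^i<\lambda<\min J^{i+1}$, and the maximal bound handles it. For the remaining $i$, use (11), (12) and Lemma 8(iii) with $s^i=t(J^i)-l$. The total is $O(\lambda^{-c\kappa K}(\log\lambda)^{2|\Gamma|})$, which is summable.

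**(c)** First let $f\ge0$ be scalar. An oscillation inequality such as (b) implies almost everywhere convergence as $\min j\to\infty$ [MSzW, Proposition 2.8]. For $\tau=2^{1/n}$, the limit $f^*$ of $\mathbf A_{\tau^j}f$ does not depend on $n$, since all these grids contain the dyadic one. Positivity and the prime number theorem give
$$\tau^{-k}f^*\le\liminf\mathbf A_Nf\le\limsup\mathbf A_Nf\le\tau^kf^*.$$
Let $n\to\infty$. Linearity, (a) and dominated convergence give the general statement. ∎

**Remark.** Parts (a) and (c) also hold with $1_{\mathbb P}$ in place of the logarithmic weight. By partial summation, the unweighted averages are convex combinations of the $\mathbf A_N$, which gives (a). The total variation distance between the two averaging measures tends to $0$. This gives (c) for bounded functions, and then in general by density.

## 9. Proof of Theorem 1

Split the sum according to whether each $n_i$ is positive, negative or zero. Theorem 2(a) then shows that
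$$f\mapsto\sup_{t\ge1}t^{-k}\sum_{|n|\le t}w(n)|f(\cdot+\mathcal Q(n))|$$
is bounded on $\ell^p(E)$. For $t\ge1$, this operator dominates both $|\mathcal A_tf|$ and $|\mathcal H_tf-\mathcal H_{2^j}f|$ up to a constant, where $2^j\le t<2^{j+1}$. The range $t<1$ is trivial. It remains to bound $\sup_j|\mathcal H_{2^j}f|$.

Take $\tau=2$, $\mathbf a=(\gamma_1+\dots+\gamma_k)_{\gamma\in\Gamma}$ and $\delta_u\xi=2^{u\mathbf a}\xi$. Let $h_u$ be the multiplier of $\mathcal H_{2^{u+1}}-\mathcal H_{2^u}$. Its kernel has bounded $\ell^1$ norm. For $u\in\mathbb Z$ put
$$\Psi_u(\xi)=\int_{\Omega_{2^{u+1}}\setminus\Omega_{2^u}}e(\xi\cdot\mathcal Q(x))\,\mathcal K(x)\,dx.$$
We claim that, for some $c''>0$, every $A$, and $K$ sufficiently large,
$$|\Psi_u(\xi)|\lesssim\min(|\delta_u\xi|,|\delta_u\xi|^{-c''}),\qquad\sup_{u\ge\lambda}\|h_u-\mathcal L_\lambda\Psi_u\|_\infty\lesssim\lambda^{-A}.\tag{18}$$

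The bound $|\delta_u\xi|$ follows from cancellation. For the other bounds, approximate $2^{uk}\mathcal K(2^ux)1_{\Omega_2\setminus\Omega_1}(x)$ by a step function on the grid of small side $\epsilon$. Discard the $O(\epsilon^{1-k})$ cubes that meet $\partial\Omega_1$, $\partial\Omega_2$ or a coordinate hyperplane. On the other cubes the error is $O(\epsilon^\sigma)$. The step function is a combination, with bounded coefficients, of $O(\epsilon^{-k})$ indicators of boxes $\prod\pm(0,b_i]$ with $\epsilon\le b_i\le3$. By (N1),
$$|\Psi_u(\xi)|\lesssim\epsilon^\sigma+\epsilon^{-C}|\delta_u\xi|^{-c}.$$
Optimizing in $\epsilon$ gives the decay.

Next take $\epsilon=\lambda^{-A/\sigma}$ and $u\ge\lambda$. By the prime number theorem with error term, each grid cube dilated by $2^u$ has $w$-mass $O((2^u\epsilon)^k)$. So the approximation also changes $h_u$ by $O(\epsilon^\sigma)$. Apply (6), with a larger exponent, to each box. This is legitimate because sign changes of the variables preserve $G$, $\Sigma_\lambda^\Gamma$ and $\eta_\lambda$, and because the $w$-mass of each dilated box equals its volume up to a relative error smaller than any power of $\lambda^{-1}$. This proves (18).

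For scalars $s,l\in\mathbb I$ set
$$\tilde\psi_s=\phi_{(s+1/3)\mathbf a}-\phi_{(s+2/3)\mathbf a},\qquad\tilde c_l=\sum_{u\in\mathbb Z}\Psi_u\tilde\psi_{u-l},$$
and for integers $j\ge\lambda$ set
$$\tilde B_j^\lambda=\sum_{|l|\le\lambda/4}\mathcal L_\lambda(\tilde c_l\,\phi_{(j-l)\mathbf a}).$$
By Lemma 7, (18) and (1), the $\tilde c_l$ satisfy (8). Define $\tilde D^\lambda$ from $\tilde B^\lambda$ as in Section 6. Since $(j-l)\mathbf a\ge3\lambda/4$, formulas (11) and (12) hold with $(j-l)\mathbf a$ in place of $t(j)-l$. Hence $\sum_\lambda[\tilde D^\lambda]_{p,E}\lesssim1$.

We have $\sum_s\tilde\psi_s=1$ away from $0$, and $\phi_{(j-l)\mathbf a}\tilde\psi_{u-l}=1_{u\ge j}\tilde\psi_{u-l}$. Therefore
$$\tilde B_u^\lambda-\tilde B_{u+1}^\lambda=\mathcal L_\lambda\Big(\Psi_u\sum_{|l|\le\lambda/4}\tilde\psi_{u-l}\Big).$$
For $\lambda\le u<2\lambda$ put $r_u=h_u-(\tilde B_u^\lambda-\tilde B_{u+1}^\lambda)$. By (18), $\|r_u\|_\infty\lesssim\lambda^{-A}$. By Theorem 3, $[r_u]_{p_0,E_0}\lesssim1$. With $A=2/\kappa$, (1) gives $[r_u]_{p,E}\lesssim u^{-2}$.

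For $j\ge\lambda_0$,
$$\mathcal H_{2^j}=\mathcal H_{2^{\lambda_0}}+\sum_{\lambda_0\le u<j}r_u+\sum_{\lambda_0\le\lambda\le j}(\tilde D_\lambda^\lambda-\tilde D_j^\lambda).$$
Each of the three terms has bounded maximal norm on $\ell^p(E)$. The finitely many operators with $j<\lambda_0$ are bounded. ∎
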